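\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\ur}{\mathrm{ur}}

\begin{document}

\begin{abstract}
We prove that if a solvable Galois extension $K$ of $\Q$ has a finite class field tower, then its Galois group can be generated by $20$ elements and at most $20\log_2[K:\Q]$ primes ramify in $K$.
\end{abstract}

\title{Galois groups of fields with finite class field tower}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

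Which finite groups occur as Galois groups of normal number fields of class number one? A number field is contained in a field of class number one exactly when its Hilbert class field tower is finite, so one may ask the same question for fields with a finite tower. For abelian groups there is a strong restriction. Fr\"ohlich \cite{Fr} showed that, for odd $p$, an abelian $p$-extension of $\Q$ with class number prime to $p$ has at most three ramified primes. Furuta \cite{Fu} showed that $\Q(\zeta_m)$ has an infinite tower once nine primes congruent to $1$ modulo $p$ divide $m$. The method of Golod and Shafarevich \cite{GS} gives an absolute bound for the number of generators whenever the Galois group is nilpotent. Koch and Venkov \cite{KV} and Schoof \cite{Sc} treated a case of dihedral type: for odd $p$, a quadratic field with a finite tower has $p$-class rank at most two.

For general Galois fields, the criteria of Golod and Shafarevich, Brumer \cite{Br}, and Roquette and Zassenhaus \cite{RZ} depend on the unit rank or the degree. They give no absolute bound for the number of generators, and the number of ramified primes that they require grows linearly with the degree. As far as we know, it has remained open whether an absolute bound holds for solvable groups. We show that it does.

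\begin{thm}\label{main}
Let $K/\Q$ be a finite Galois extension with solvable Galois group. Suppose that the Hilbert class field tower of $K$ is finite, for example that $K$ has class number one. Then
\begin{itemize}
\item[(a)] $\Gal(K/\Q)$ can be generated by $20$ elements, and
\item[(b)] at most $20\log_2[K:\Q]$ prime numbers ramify in $K$.
\end{itemize}
\end{thm}

This follows from a form of the Golod--Shafarevich theorem in which the degree does not appear and the Galois group is arbitrary.

\begin{thm}\label{H1}
Let $p$ be a prime and let $K/\Q$ be a finite Galois extension whose $p$-class field tower is finite. Then
$$
\dim H^1(\Gal(K/\Q),M)<21\dim M
$$
for every finite nonzero $\F_p[\Gal(K/\Q)]$-module $M$. If $\Gal(K/\Q)$ is solvable, then $21$ can be replaced by $19$.
\end{thm}

The solvable case does not use the classification of finite simple groups. The general case uses it through a theorem of Aschbacher and Guralnick \cite{AG}.

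We prove these theorems in Sections 2--4. We also deduce that, for almost all elliptic curves $E/\Q$, every division field $\Q(E[m])$ with $m\ge2$ has an infinite class field tower. Joshi and McLeman \cite{JM} proved this for each curve without complex multiplication and almost all $m$ prime to an integer depending on $E$, using the cyclotomic subfield for $m$ with many prime factors.

In the last section we obtain a sharp bound, by a different argument, when $p\nmid[K:\Q]$. In that case, if the $p$-class field tower is finite, the $p$-class group is generated by two elements as a Galois module. This extends the theorem of Koch and Venkov from quadratic fields to all Galois fields.

\section{\bf Local and global cohomology}

Throughout, an unramified extension is also unramified at the infinite places. In this section and the next, $L/\Q$ is a finite Galois extension with group $G$, and $p$ is a prime that does not divide the class number of $L$. Thus $L$ has no nontrivial unramified Galois $p$-extension. A \emph{module} is a finite $\F_p[G]$-module, and $h^i$ denotes the dimension of $H^i$ over $\F_p$.

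Let $\Gamma\supseteq\Gamma_L$ be the absolute Galois groups of $\Q$ and $L$. For each place $v$ of $\Q$, fix a decomposition group $\Gamma_v\subset\Gamma$ with inertia group $I_v$, where $I_\infty=\Gamma_\infty$. For finite $v$, fix a Frobenius element $\phi_v\in\Gamma_v$. Put
$$
J_v=I_v\cap\Gamma_L,\qquad D_v=\Gamma_v/J_v .
$$

A cocycle with values in a $G$-group is a continuous map satisfying $z(gh)=z(g)\cdot gz(h)$. It is cohomologous to the cocycles $g\mapsto b^{-1}z(g)\cdot gb$. We call a cocycle on $\Gamma_v$ \emph{unramified} if it is trivial on $I_v$.

\begin{lemma}\label{factor}
Let $U$ be a finite $p$-group with an action of $G$, and let $z:\Gamma\to U$ be a cocycle that is trivial on every $J_v$. Then $z$ factors through $G$.
\end{lemma}

\begin{proof}
The cocycle defines a homomorphism $\Gamma\to U\rtimes G$. Its kernel is a subgroup of $\Gamma_L$ of $p$-power index. It is normal in $\Gamma$ and contains every $J_v$, so it contains all inertia groups of $\Gamma_L$. Its fixed field is therefore an unramified Galois $p$-extension of $L$, hence equals $L$.
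\end{proof}

For a module $M$, inflation gives inclusions
$$
H^1_{\ur}(\Gamma_v,M):=H^1(\Gamma_v/I_v,M^{I_v})\subseteq H^1(D_v,M)\subseteq H^1(\Gamma_v,M).
$$
Let $a_v(M)$ be the dimension of $H^1(D_v,M)/H^1_{\ur}(\Gamma_v,M)$. It is zero when $v$ is unramified in $L$. Also put
\begin{align*}
\Sha^2(M)&=\ker\Big(H^2(\Gamma,M)\to\prod_vH^2(\Gamma_v,M)\Big),\\
C(M)&=\operatorname{coker}\Big(H^1(\Gamma,M)\to\bigoplus_vH^1(\Gamma_v,M)/H^1_{\ur}(\Gamma_v,M)\Big).
\end{align*}

The next lemma takes the place of the bound for the Schur multiplier by local terms and units that is used in the theory of central class fields (see \cite{Fr}, \cite{Fu} and \cite[Prop.~7]{MSW}). Related estimates with nontrivial coefficients are proved by Liu \cite{Li}.

\begin{lemma}\label{duality}
Let $M$ be a module.
\begin{itemize}
\item[(a)] $a_v(M)\le\dim M$ for $v\ne p$, and $a_p(M)\le2\dim M$.
\item[(b)] If $M$ is simple, then $\sum_va_v(M)\le h^1(G,M)+\dim M$.
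\item[(c)] $\dim\Sha^2(M)+\dim C(M)\le h^1(G,M)+2\dim M$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M'=\Hom(M,\mu_p)$. For finite $v$, the space $H^1_{\ur}(\Gamma_v,M)$ has dimension $h^0(\Gamma_v,M)$. By local duality and the local Euler characteristic formula, its codimension in $H^1(\Gamma_v,M)$ is $h^0(\Gamma_v,M')$ if $v\neq p$, and $h^0(\Gamma_v,M')+\dim M$ if $v=p$. Since $\Gamma_\infty$ is cyclic, $h^1(\Gamma_\infty,M)\le\dim M$. This proves (a).

Suppose we are given subspaces $\mathcal L_v\subseteq H^1(\Gamma_v,M)$, equal to $H^1_{\ur}(\Gamma_v,M)$ for almost all $v$. Let $H^1_{\mathcal L}(M)$ be the space of global classes that restrict into $\mathcal L_v$ for every $v$. Define $H^1_{\mathcal L^\perp}(M')$ in the same way, using the annihilators of the $\mathcal L_v$. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} states that
\begin{multline*}
\dim H^1_{\mathcal L}(M)-\dim H^1_{\mathcal L^\perp}(M')\\
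=h^0(\Gamma,M)-h^0(\Gamma,M')+\sum_v\big(\dim\mathcal L_v-h^0(\Gamma_v,M)\big).
\end{multline*}
Put $\epsilon=h^0(\Gamma,M')+h^0(\Gamma_\infty,M)-h^0(\Gamma,M)$. Clearly $\epsilon\le2\dim M$. If $M$ is simple, then $\epsilon\le\dim M$. Indeed, the first term vanishes unless $M\simeq\mu_p$, and in that case the last two terms cancel.

First take $\mathcal L_v=H^1(D_v,M)$. By Lemma \ref{factor}, $H^1_{\mathcal L}(M)=H^1(G,M)$. The formula gives $\sum_va_v(M)\le h^1(G,M)+\epsilon$, which proves (b).

Now take $\mathcal L_v=H^1_{\ur}(\Gamma_v,M)$. Then $H^1_{\mathcal L}(M)\subseteq H^1(G,M)$, and the formula gives $\dim H^1_{\mathcal L^\perp}(M')\le h^1(G,M)+\epsilon$. Dividing the Poitou--Tate sequence \cite[(8.6.10)]{NSW} by $\prod_v\mathcal L_v$ and its image, we obtain an exact sequence
$$
0\longrightarrow C(M)\longrightarrow H^1_{\mathcal L^\perp}(M')^\vee\longrightarrow\Sha^2(M)\longrightarrow0 .
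$$
This proves (c).
\end{proof}

\section{\bf Lifting cocycles}

We use the Golod--Shafarevich inequality in the following form (see \cite[Sections 2 and 4]{Er}). Give positive integer weights $w_i$ to finitely many noncommuting variables $X_i$ over a field. Consider power series $f_j$ in these variables, where $f_j$ involves only monomials of weight at least $w_j'\ge1$. If the quotient of the power series ring by the closed ideal generated by the $f_j$ is finite dimensional, then
\begin{equation}\label{GSineq}
1-\sum_it^{w_i}+\sum_jt^{w'_j}>0
\end{equation}
for every $0<t<1$ at which the last sum converges.

We apply this to an auxiliary graded algebra. Its relations are imposed one degree at a time in order to remove obstructions, as in the construction of noncommutative deformation rings \cite{La}. The separation into local and global relations is familiar from the deformation theory of Galois representations \cite{Bo}. The point here is that a ramified place $v$ will cost a number of relations proportional to $a_v(V)$, so the total number of ramified places plays no role.

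\begin{prop}\label{lift}
Let $\rho$ be a real number such that $h^1(G,M)\le\rho\dim M$ for every module $M$. Let $V$ be a simple module of dimension $n$, let $N$ be the kernel of the action of $G$ on $V$, and let $d$ be the dimension of the image of the restriction map $H^1(G,V)\to\Hom(N,V)$. Then
$$
\frac dn\,x<1+(\rho+3)x^2+(3\rho+4)\frac{x^2}{1-x}\qquad\text{for }0<x<1 .
$$
\end{prop}

\begin{proof}
We may assume that $d>0$. Choose cocycles $c_1,\dots,c_d:G\to V$ whose restrictions to $N$ are linearly independent, and regard them as cocycles on $\Gamma$. Write $a_v=a_v(V)$. By Lemma \ref{duality}, $\sum_va_v\le(\rho+1)n$. Moreover, $a_v^2\le na_v$ for $v\ne p$, and $a_p^2\le na_p+2n^2$. Therefore
\begin{equation}\label{av}
\sum_va_v\le(\rho+1)n,\qquad\sum_va_v^2\le(\rho+3)n^2 .
\end{equation}

Let $R=\bigoplus_jR_j$ be a quotient of the free algebra $\F_p\langle X_1,\dots,X_d\rangle$ by homogeneous relations of degree at least $2$. At the start there are no relations. Consider the graded algebra
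$$
A=\bigoplus_{j\ge0}A_j,\qquad A_j=V^{\otimes j}\otimes R_j,
$$
with product $(\alpha\otimes r)(\alpha'\otimes r')=(\alpha\otimes\alpha')\otimes rr'$. The group $G$ acts on $A$ through $V$. Let $U_m$ be the group of elements of $A/A_{>m}$ with constant term $1$. It is a finite $p$-group, and
\begin{equation}\label{central}
1\longrightarrow1+A_m\longrightarrow U_m\longrightarrow U_{m-1}\longrightarrow1
\end{equation}
is a central extension of $G$-groups. Adding relations of degree $m$ to $R$ does not change $U_{m-1}$. Whenever we add relations, we replace all objects already constructed by their images.

If $B$ is a finite dimensional vector space, the \emph{coefficients} of an element of $B\otimes R_j$ are the $\dim B$ elements of $R_j$ obtained by expanding it in a basis of $B$.

Put $c=\sum_ic_i\otimes X_i$, a cocycle with values in $A_1$. For each $v$, choose cocycles $f_{v,1},\dots,f_{v,a_v}:D_v\to V$ that represent a basis of $H^1(D_v,V)/H^1_{\ur}(\Gamma_v,V)$. There are elements $Y_{v,k}\in R_1$ such that $c|_{\Gamma_v}$ is cohomologous to the sum of an unramified cocycle and
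$$
\xi_v=\sum_{k=1}^{a_v}f_{v,k}\otimes Y_{v,k}.
$$
Let $\mathcal Y_v\subseteq R_1$ be the span of the $Y_{v,k}$, and define
$$
S_{v,m}=\{s\in U_m:\ sy=ys=y\text{ in }A/A_{>m}\text{ for all }y\in V\otimes\mathcal Y_v\}.
$$
This is a $G$-stable subgroup of $U_m$ containing $1+A_m$.

We prove the following statement by induction on $m$.

\smallskip
\emph{After imposing at most $(3\rho+4)n^j$ relations in each degree $j$ with $2\le j\le m$, and at most $(\rho+3)n^2$ further relations in degree $2$, there is a cocycle $z_m:\Gamma\to U_m$ lifting $1+c$ with this property: for every $v$, the restriction of $z_m$ to $\Gamma_v$ is cohomologous to a cocycle $u_v+\xi_v$, where $u_v$ is an unramified cocycle with values in $S_{v,m}$.}
\smallskip

For $m=1$ we have $S_{v,1}=U_1$, and we take $z_1=1+c$. Let $m\ge2$, and suppose that $z_{m-1}$ and the corresponding $u_v$ are given.

\smallskip
\emph{Step 1: local lifts.} If $m=2$, impose the relations $Y_{v,k}Y_{v,k'}=0$ for all $v,k,k'$. By (\ref{av}), there are at most $(\rho+3)n^2$ of these. For every $m$ and every finite $v$, impose the relations
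$$
rY_{v,k}=Y_{v,k}\,r=0\qquad(1\le k\le a_v),
$$
where $r$ runs through the $n^{m-1}$ coefficients of the component of degree $m-1$ of $u_v(\phi_v)$. These relations have degree $m$. By (\ref{av}), there are at most $2(\rho+1)n^m$ of them.

For finite $v$, the element $u_v(\phi_v)$ is fixed by $I_v$, since $u_v$ is unramified. Lift it to $U_m$ by taking the component of degree $m$ to be zero. The lift is again fixed by $I_v$. It also lies in $S_{v,m}$: its components of degrees $1,\dots,m-2$ annihilate $V\otimes\mathcal Y_v$ on both sides because $u_v(\phi_v)\in S_{v,m-1}$, and its component of degree $m-1$ does so by the new relations. Since $\Gamma_v/I_v$ is the free profinite group on $\phi_v$, this lift is the value at $\phi_v$ of a unique unramified cocycle $\tilde u_v:\Gamma_v\to S_{v,m}$, and $\tilde u_v$ lifts $u_v$. For $v=\infty$ we have $u_v=1$ and we put $\tilde u_v=1$.

The product of two elements of $V\otimes\mathcal Y_v$ is zero. Together with the definition of $S_{v,m}$, this gives, for $g,h\in\Gamma_v$,
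\begin{align*}
\big(\tilde u_v(g)+\xi_v(g)\big)\cdot g\big(\tilde u_v(h)+\xi_v(h)\big)
&=\tilde u_v(g)\cdot g\tilde u_v(h)+\xi_v(g)+g\xi_v(h)\\
&=\tilde u_v(gh)+\xi_v(gh).
\end{align*}
So $\tilde u_v+\xi_v$ is a cocycle lifting $u_v+\xi_v$. Since $U_m\to U_{m-1}$ is surjective, it is cohomologous to a cocycle $\sigma_v:\Gamma_v\to U_m$ that lifts $z_{m-1}|_{\Gamma_v}$.

\smallskip
\emph{Step 2: a global lift.} The obstruction to lifting $z_{m-1}$ through (\ref{central}) lies in $H^2(\Gamma,A_m)=H^2(\Gamma,V^{\otimes m})\otimes R_m$. By Step 1, it lies in $\Sha^2(V^{\otimes m})\otimes R_m$. Impose its $\dim\Sha^2(V^{\otimes m})$ coefficients as relations. The obstruction is functorial in $R$, so it is now zero. Hence $z_{m-1}$ lifts to a cocycle $\tilde z:\Gamma\to U_m$.

\smallskip
\emph{Step 3: correcting the lift.} For each $v$ we have $\tilde z|_{\Gamma_v}=\sigma_v+\delta_v$, where $\delta_v$ is a cocycle with values in $A_m$. For almost all $v$, the group $I_v$ acts trivially on $A$, we have $\xi_v=0$, and $\tilde z$ is trivial on $I_v$. For these $v$, both $\sigma_v$ and $\delta_v$ are unramified. The family $(\delta_v)$ therefore defines an element of $C(V^{\otimes m})\otimes R_m$. Impose its $\dim C(V^{\otimes m})$ coefficients as relations.

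There is now a cocycle $\delta:\Gamma\to A_m$ such that, for every $v$, the difference $\delta_v-\delta|_{\Gamma_v}$ is cohomologous to an unramified cocycle $\eta_v$. Put $z_m=\tilde z-\delta$. Since $1+A_m$ is central, $z_m$ is a cocycle, and its restriction to $\Gamma_v$ is cohomologous to $(\tilde u_v+\eta_v)+\xi_v$. The cocycle $\tilde u_v+\eta_v$ is unramified and has values in $S_{v,m}$.

By Lemma \ref{duality}(c), Steps 2 and 3 together use at most $(\rho+2)n^m$ relations. Since $2(\rho+1)+(\rho+2)=3\rho+4$, the induction is complete.

\smallskip
Now take $m=\#G$. Each $u_v+\xi_v$ is trivial on $J_v$, and $J_v$ acts trivially on $U_m$. Hence $z_m$ is trivial on every $J_v$, and by Lemma \ref{factor} it factors through $G$. Since $N$ acts trivially on $A$, the restriction of $z_m$ to $N$ is a homomorphism. Its image is a $p$-group $Q$ of order at most $m$. The augmentation ideal of $\F_p[Q]$ is nilpotent of dimension less than $m$, so its $m$th power is zero. Therefore
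$$
\big(z_m(g_1)-1\big)\cdots\big(z_m(g_m)-1\big)=0\qquad\text{for all }g_1,\dots,g_m\in N.
$$
In degree $m$ this says that $c(g_1)\cdots c(g_m)=0$ in $V^{\otimes m}\otimes R_m$. Applying linear forms $\lambda_1,\dots,\lambda_m$ to the $m$ factors $V$, we find that
$$
\Big(\sum_i\lambda_1(c_i(g_1))X_i\Big)\cdots\Big(\sum_i\lambda_m(c_i(g_m))X_i\Big)=0\quad\text{in }R_m .
$$
The $c_i|_N$ are linearly independent, so the elements $\sum_i\lambda(c_i(g))X_i$, with $g\in N$ and $\lambda\in\Hom(V,\F_p)$, span $R_1$. It follows that $R_m=0$, so $R$ is finite dimensional. Inequality (\ref{GSineq}), with all $w_i=1$ and $t=x/n$, gives the result.
\end{proof}

\section{\bf Proof of Theorems \ref{main} and \ref{H1}}

Let $K/\Q$ be a finite Galois extension with finite $p$-class field tower, and let $L$ be the top of that tower. Then $L/\Q$ is Galois and $p$ does not divide the class number of $L$, so Sections 2 and 3 apply to $G=\Gal(L/\Q)$. If $\Gal(K/\Q)$ is solvable, then so is $G$.

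\begin{proof}[Proof of Theorem \ref{H1}]
Let $\rho$ be the largest value of $h^1(G,V)/\dim V$ for simple modules $V$, and let $V$ attain it. Induction on the length shows that $h^1(G,M)\le\rho\dim M$ for every module $M$. Proposition \ref{lift} with $x=1/10$ gives
\begin{equation}\label{numbers}
90\,\frac dn<967+39\rho .
\end{equation}
By the inflation-restriction sequence, $d=\rho n-h^1(G/N,V)$.

Suppose that $G$ is solvable. We claim that $H^1(G/N,V)=0$. This is clear if $G/N$ is trivial. Otherwise, let $H$ be a minimal normal subgroup of $G/N$. Since $V$ is faithful and simple, $V^H=0$. So $H$ is not a $p$-group. As it has prime power order, its order is prime to $p$, and the claim follows by inflation-restriction. Thus $d=\rho n$, and (\ref{numbers}) gives $\rho<967/51<19$.

In general, Aschbacher and Guralnick \cite{AG} proved that the first cohomology group of a finite group with coefficients in a faithful simple module is smaller than the module. Thus $d>(\rho-1)n$, and (\ref{numbers}) gives $\rho<1057/51<21$.

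This proves the theorem for $G$. It follows for $\Gal(K/\Q)$ because inflation is injective on $H^1$.
\end{proof}

\begin{prop}\label{brumer}
Let $K/\Q$ be a solvable Galois extension with finite $p$-class field tower. Then at most $20\ord_p[K:\Q]$ prime numbers have ramification index in $K$ divisible by $p$.
\end{prop}

\begin{proof}
We may assume that $p$ divides $[K:\Q]$. Let $1=G_0\subset\dots\subset G_s=\Gal(K/\Q)$ be a chief series. Let $q\ne p$ be a prime whose ramification index is divisible by $p$. Choose the largest $i$ such that the image $T$ of $I_q$ in $G_s/G_i$ has order divisible by $p$, and assign to $q$ the chief factor $V=G_{i+1}/G_i$.

The image of $I_q$ in $G_s/G_{i+1}$ has order prime to $p$. So $V$ is an elementary abelian $p$-group, hence a simple module, and $T\cap V$ is a normal Sylow $p$-subgroup of $T$. Since $q\ne p$, the inertia group $T$ also has a normal $p$-complement $T'$. Therefore $T=T'\times(T\cap V)$, and both factors are characteristic in $T$.

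The projection $I_q/J_q\to T\cap V\subseteq V$ is thus a $D_q$-equivariant cocycle. Its class is not zero, since its restriction to a Sylow $p$-subgroup of $I_q/J_q$, which acts trivially on $V$, is a nonzero homomorphism. Because $\Gamma_q/I_q\simeq\widehat\Z$ has cohomological dimension one,
$$
H^1(D_q,V)/H^1_{\ur}(\Gamma_q,V)\simeq H^1(I_q/J_q,V)^{D_q}.
$$
Hence $a_q(V)\ge1$.

By Lemma \ref{duality}(b) and Theorem \ref{H1} applied to $L$, fewer than $20\dim V$ primes are assigned to a given chief factor $V$. The dimensions of the chief factors of $p$-power order add up to $\ord_p[K:\Q]$. So there are fewer than $20\ord_p[K:\Q]$ primes $q\ne p$ to count, and the prime $p$ adds at most one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The $p$-class field tower of $K$ is finite for every $p$. Part (b) follows by summing the bound of Proposition \ref{brumer} over the primes $p$ dividing $[K:\Q]$.

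For (a) we count complements, following Gasch\"utz \cite{Ga}. Suppose that (a) fails, and let $\overline G$ be a quotient of $\Gal(K/\Q)$ of least order that cannot be generated by $20$ elements. Let $V$ be a minimal normal subgroup of $\overline G$. It is an elementary abelian $p$-group for some $p$. Fix $20$ generators of $\overline G/V$. Each of their $(\#V)^{20}$ lifts to $\overline G$ generates a proper subgroup that maps onto $\overline G/V$. By the minimality of $V$, this subgroup is a complement to $V$. Different lifts give different complements. On the other hand, the number of complements is the number of cocycles $\overline G/V\to V$. By Theorem \ref{H1}, this is at most
$$
\#V\cdot\#H^1(\overline G/V,V)\le\#V\cdot\#H^1(\Gal(K/\Q),V)<(\#V)^{20},
$$
a contradiction.
\end{proof}

When $K$ contains the $p$th roots of unity, neither solvability nor the degree is needed.

\begin{cor}\label{mu}
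Let $K/\Q$ be a finite Galois extension containing $\mu_p$. If at least $22$ primes $q\ne p$ have ramification index in $K$ divisible by $p$, then the $p$-class field tower of $K$ is infinite.
\end{cor}

\begin{proof}
Suppose the tower is finite. For each such $q$, the Kummer class of $q$ in $H^1(\Gamma_q,\mu_p)$ is ramified, and it becomes unramified over the completion of $L$. So $a_q(\mu_p)\ge1$. But $\sum_va_v(\mu_p)<22$, by Lemma \ref{duality}(b) and Theorem \ref{H1} applied to $L$.
\end{proof}

\begin{cor}\label{elliptic}
Order the elliptic curves $E:y^2=x^3+ax+b$, with $a,b\in\Z$, by the height $\max(|a|^3,b^2)$. For a set of curves of density one, the field $\Q(E[m])$ has an infinite $p$-class field tower for every $m\ge2$ and every prime $p$ dividing $m$.
\end{cor}

\begin{proof}
A finite extension of a field with an infinite $p$-class field tower again has one, so we may take $m=p$. The field $\Q(E[p])$ contains $\mu_p$. If a prime $q\ge5$ divides $4a^3+27b^2$ exactly once, then $q\nmid a$, so $E$ has multiplicative reduction at $q$ and $\ord_q(j_E)=-1$. By the theory of the Tate curve, $p$ then divides the ramification index of $q$ in $\Q(E[p])$ for every $p\ne q$. By Corollary \ref{mu}, it is enough that there be $23$ such primes $q$.

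The condition on $(a,b)$ at $q$ is a congruence modulo $q^2$ of density $(q-1)^2/q^3$. These conditions are independent for distinct $q$, and the sum of their densities diverges. So the density of the pairs that satisfy fewer than $23$ of the conditions with $q\le z$ tends to zero as $z\to\infty$.
\end{proof}

\section{\bf Remarks}

\begin{itemize}
\item[(i)] We do not claim that $20$ is the best constant in Theorem \ref{main}(a), but it cannot be replaced by $3$. The field $\Q(\sqrt{-1},\sqrt3,\sqrt5,\sqrt7)$ has Galois group $(\Z/2\Z)^4$ and root discriminant $\sqrt{420}<21$. Its class field tower is finite, since an infinite tower requires root discriminant greater than $22$ (see \cite{Od}).

\item[(ii)] For a nonsolvable group, Theorem \ref{H1} controls the abelian chief factors only. It does not bound the number of generators of a large power of $A_5$, for example. We do not know whether Theorem \ref{main}(a) holds, with some constant, for all finite groups.

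\item[(iii)] The module in Theorem \ref{H1} cannot be restricted to the trivial one if we want Theorem \ref{main}. For odd $p$, the group $\F_p^{\,s}\rtimes\F_p^\times$ has cyclic abelianization and needs $s+1$ generators. Its subgroup $\F_p^{\,s}$ has index $p-1$, so the usual criterion applied to that subgroup gives a bound that depends on $p$.
\end{itemize}

\section{\bf A sharp bound when $p$ does not divide the degree}

When $p\nmid[K:\Q]$, the Galois group acts on a presentation of the $p$-class tower group. Koch and Venkov \cite{KV} used such an action to show that the relations lie deep in the presentation; see also \cite{Sc} and \cite{KL}. We combine their idea with weights chosen so that the unknown parts of the class group cancel. Let $Cl_K$ denote the class group of $K$.

\begin{thm}\label{sharp}
Let $K/\Q$ be a finite Galois extension with group $\Delta$, and let $p$ be a prime not dividing $\#\Delta$. If the $p$-class field tower of $K$ is finite, then $Cl_K\otimes\Z_p$ can be generated by two elements as a $\Z_p[\Delta]$-module.
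\end{thm}

Two cannot be replaced by one. The field $\Q(\sqrt{-4027})$ has $3$-class group $(\Z/3\Z)^2$, on which $\Delta$ acts by $\pm1$, and its $3$-class field tower is finite \cite{ST}.

Let $L$ be the top of the tower and put $P=\Gal(L/K)$. By the Schur--Zassenhaus theorem, $\Gal(L/\Q)\simeq P\rtimes\Delta$. Let $k=\overline{\F}_p$. In what follows, $W$ runs through the isomorphism classes of simple $k[\Delta]$-modules. Let $d_W$, $r_W$ and $e_W$ be the multiplicities of $W$ in
$$
H_1(P,k)\simeq Cl_K\otimes k,\qquad H_2(P,k),\qquad\text{and}\qquad O_K^\times\otimes k,
$$
respectively.

\begin{lemma}\label{relations}
We have $r_W\le d_W+e_W$ and $e_W\le\dim W$. If $p$ is odd and $W$ is trivial, then $e_W=0$.
\end{lemma}

\begin{proof}
This is the argument of \cite{Ro}, with the action of $\Delta$ retained. The class group of $L$ has order prime to $p$ and $L/K$ is unramified. So the class group and the unit ideles of $L$ are cohomologically trivial $P$-modules. If $C_L$ is the idele class group, class field theory gives $\Delta$-equivariant isomorphisms
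$$
H_2(P,\Z)\simeq\widehat H^{-1}(P,C_L)\simeq\widehat H^0(P,O_L^\times),
$$
and the last group is a quotient of $O_K^\times$. The first inequality follows from the exact sequence
$$
0\longrightarrow H_2(P,\Z)/p\longrightarrow H_2(P,\F_p)\longrightarrow Cl_K[p]\longrightarrow0,
$$
since $Cl_K[p]$ and $Cl_K/p$ have the same composition factors.

Let $\iota\in\Delta$ be a complex conjugation. By Dirichlet's unit theorem, the units modulo torsion contribute $\dim W^\iota$ to $e_W$ if $W$ is nontrivial, and $0$ if $W$ is trivial. The roots of unity contribute only if $\mu_p\subset K$ and $W=\mu_p\otimes k$, and then they contribute $1$. For odd $p$ this $W$ has $W^\iota=0$, and for $p=2$ it is trivial. The remaining assertions follow.
\end{proof}

Let $V$ be a faithful $k[\Delta]$-module. The elements of $\Delta$ act on $V$ by distinct nonzero matrices, so every function on $\Delta$ is a polynomial in the matrix entries with no terms of degree less than $2$. Hence every $W$ occurs in $V^{\otimes j}$ for some $j\ge2$. Let $w(W)$ be the least such $j$.

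\begin{lemma}\label{weighted}
For $0<t<1$,
\begin{equation}\label{key}
\sum_{W\subseteq V}d_W\dim W\,\big(t-t^{w(W)}\big)<1+\sum_We_W\dim W\,t^{w(W)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the augmentation ideal of $k[P]$, and let $X=\mathfrak m/\mathfrak m^2=H_1(P,k)$. An equivariant section $X\to\mathfrak m$ gives an equivariant surjection from the completed tensor algebra of $X$ onto $k[P]$. Its kernel $\mathfrak b$ involves only words of length at least $2$, and
$$
\mathfrak b/(X\mathfrak b+\mathfrak bX)\simeq\operatorname{Tor}_2^{k[P]}(k,k)=H_2(P,k).
$$
So $\mathfrak b$ is generated as a closed ideal by a submodule $Y\simeq H_2(P,k)$.

Give the $W$-isotypic part of $X$ weight $1$ if $W$ occurs in $V$, and weight $w(W)$ otherwise. Then every simple constituent of the span of the words of weight $j$ occurs in $V^{\otimes j}$. The $W$-isotypic part of $Y$ therefore involves only words of weight at least $w(W)$. Apply (\ref{GSineq}) to bases of the isotypic parts of $X$ and $Y$, and use $r_W\le d_W+e_W$. For $W$ not occurring in $V$, the terms containing $d_W$ cancel. What remains is (\ref{key}).
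\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
By Nakayama's lemma, it suffices to show that $d_W\le2\dim W$ for all $W$. Suppose that $W_0$ has dimension $n$ and $d_{W_0}\ge2n+1$. Replace $K$ by the fixed field of the kernel of $W_0$. The tower remains finite, and $d_{W_0}$ is unchanged because $p\nmid\#\Delta$. So we may assume that $W_0$ is faithful. Since $\Q$ has class number one, $\Delta\ne1$. In each case we contradict (\ref{key}).

First let $n\ge2$, and take $V=W_0$. The matrix coefficients of $V^{\otimes j}$ are forms of degree $j$ in the $n^2$ matrix coefficients of $V$. Hence
$$
\sum_{W\subseteq V^{\otimes j}}(\dim W)^2\le\binom{n^2+j-1}{j}.
$$
By Lemma \ref{relations}, the right side of (\ref{key}) is at most
\begin{equation}\label{binomial}
1+\sum_{j\ge2}\binom{n^2+j-1}{j}t^j=(1-t)^{-n^2}-n^2t .
\end{equation}

If $n\ge3$, take $t=1/(n^2+1)$, so that $n^2t=1-t$. The left side of (\ref{key}) is at least $(2n^2+2)t(1-t)=2(1-t)$. We obtain
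$$
3<(1-t)^{-n^2-1}=(1+n^{-2})^{n^2+1}\le(10/9)^{10}<3,
$$
which is absurd.

If $n=2$, take $t=1/5$. Then (\ref{binomial}) is less than $1.65$. If $w(V)\ge3$, the left side of (\ref{key}) is at least $10(t-t^3)=1.92$. If $w(V)=2$, the left side is at least $10(t-t^2)=1.6$. In that case $V\otimes V$ contains both $V$ and $\det V$, so it is the sum of $V$ and two characters. The coefficient $10$ of $t^2$ in (\ref{binomial}) can then be replaced by $6$, and the right side of (\ref{key}) is less than $1.49$.

Now let $n=1$. Then $W_0$ is a character $\chi$ of order $g\ge2$, and the simple modules are the powers of $\chi$. If $p$ is odd, take $V=\chi$ and $t=1/2$. We have $w(\chi^j)=j$ for $2\le j\le g+1$, and $e_{\chi^g}=0$. The right side of (\ref{key}) is at most
$$
1+\sum_{j=2}^{g+1}2^{-j}-2^{-g}=3\big(2^{-1}-2^{-g-1}\big),
$$
and the left side is at least this large.

Finally, let $n=1$ and $p=2$. Then $g$ is odd, and $\chi^2$ is a conjugate of $\chi$ over $\F_2$ distinct from $\chi$. So $d_{\chi^2}=d_\chi\ge3$. Take $V=\chi\oplus\chi^2$ and $t=1/3$. If $g=3$, then $w(W)=2$ for all three characters. The left side of (\ref{key}) is then at least $4/3$, and the right side is at most $4/3$. If $g\ge5$, then $w(\chi)\ge3$, so the left side is at least $3(t-t^2)+3(t-t^3)=14/9$. Three characters have $w(W)=2$, and for each $j\ge3$ only $\chi^{2j-1}$ and $\chi^{2j}$ can have $w(W)=j$. The right side is therefore at most $1+3t^2+2t^3/(1-t)=13/9$. Thus (\ref{key}) fails in every case.
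\end{proof}

\end{document}
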